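\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\head}[1]{\medskip\noindent\underline{\textit{#1}}}
\allowdisplaybreaks

\begin{document}
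\title{\normalsize\textbf{GRAM DETERMINANTS, HERMITE EXPANSIONS AND THE SCALING EXPONENTS\\ OF THE KRAICHNAN MODEL IN HIGH DIMENSION}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stationary passive scalar of Kraichnan's model on $\R^d$, advected by an incompressible white-in-time Gaussian field of H\"older exponent $\alpha\in(0,1)$. In 1998, Balkovsky and Lebedev predicted the whole curve of scaling exponents $\zeta_p$ of its structure functions in high dimension: a parabola up to the order $p_c=d(1-\alpha)/(2\alpha)$, followed by a plateau. We prove this formula for every $\alpha\in(0,1)$, in the sense that $\zeta_{sd}/d$ converges to the predicted function of $s$, uniformly on bounded sets. As a consequence, the large increments of the scalar obey a log-normal large deviation law. Our upper bound on the structure functions rests on a supermartingale property of Gram determinants of fluid particles. Our lower bound uses Hermite expansions to compare the stationarity equation with a diffusion on positive-definite matrices.
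\end{abstract}

\paragraph{Notation.} We fix $\alpha\in(0,1)$ and set $\gamma:=2-2\alpha$. The dimension $d$ is always large enough, and $o(1)$ refers to $d\to\infty$. We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|_{\op}$ for the operator norm, $A:B=\tr(AB^T)$, and $\preceq$ for the order of symmetric matrices. Moreover, $\be$ is a unit vector, $\partial_v=v\cdot\nabla$, $\Delta_\Sigma=\Sigma:\nabla^2$, $P_k=I-kk^T/|k|^2$, and $g_\Sigma$ is the centred Gaussian density with covariance $\Sigma$. For a random vector $X$, $\|X\|_p=(\E|X|^p)^{1/p}$. Positive constants $c,C$ may change from line to line and do not depend on $d$, while $c_d,C_d$ may depend on $d$ and on all the data of the model.

\tableofcontents

\section{Introduction}
In the statistical theory of turbulence, the intermittency of a field $\theta$ is measured by its \textit{structure functions}
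\[
S_p(r):=\E|\theta(r\be)-\theta(0)|^p ,
\]
which are expected to behave like $r^{\zeta_p}$ as $r\to0$, with exponents that are nonlinear in $p$. The reference model for this phenomenon is due to Kraichnan \cite{Kr68} (see \cite{FGV01} for a review). There, $\theta$ is the stationary solution of
\begin{equation}\label{SPDE}
\dd\theta+U(\circ\,\dd t)\cdot\nabla\theta=F(\dd t)
\end{equation}
on $\R^d$, where $U$ and $F$ are independent Gaussian fields, white in time. The velocity $U$ is incompressible with H\"older exponent $\alpha$ in space, and the source $F$ is smooth. Dimensional analysis gives $\zeta_p=(1-\alpha)p$. Perturbative computations for small $\alpha$ \cite{GK95,BGK96} and for large $d$ \cite{CFKL95,CF96} produce a correction $-\alpha p(p-2)/(d+2)$, but they apply only as long as this correction is relatively small. In order to describe the whole curve, Balkovsky and Lebedev \cite{BL98} evaluated a path integral by a formal saddle-point method. For large $d$ they obtained $\zeta_p\approx d\,\cZ(p/d)$, where
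\begin{equation}\label{BL}
\cZ(s):=\begin{cases}(1-\alpha)s-\alpha s^2, & 0\le s\le s_c,\\[1mm] \dfrac{(1-\alpha)^2}{4\alpha}, & s\ge s_c,\end{cases}
\qquad s_c:=\frac{1-\alpha}{2\alpha}.
\end{equation}
The plateau is known as \textit{saturation of intermittency}; see \cite{Ch97} for an earlier prediction of this kind and \cite{CLMV01} for simulations. The purpose of this paper is to prove \eqref{BL}. Our contributions are the following.
\begin{enumerate}[label=\textbf{(\alph*)}]
\item In \cite{LR02}, Le Jan and Raimond construct the model as a flow of Markov kernels. Its stationary correlation functions are studied in \cite{Ha03}, and anomalous dissipation and the sharp regularity for $p=2$ are established in \cite{Ro24,DGP25}; see also \cite{Wsp26} for $W^{s,p}$ regularity. The problem of making the computations of $\zeta_p$ rigorous is raised in \cite{Dr26}. For a different, time-independent model, Armstrong and Zahedi \cite{AZ26} identify anomalous exponents to leading order in a small Hurst parameter. In Theorem \ref{Main}, we prove \eqref{BL} for every $\alpha\in(0,1)$ and on both sides of $s_c$. In this regime the anomaly is of the same order as the exponent itself, and to our knowledge neither branch of the formula had been proved. Corollary \ref{LogNormal} gives the corresponding large deviation law.
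\item Negative powers of $\det(XX^T)$ are known to be superharmonic functions of a rectangular matrix $X$ (see e.g.\ \cite{MK15}). In Theorem \ref{Gram}, we use a version of this fact for the Kraichnan flow to show that $k+1$ particles stay close together with probability at most $e^{-kd/4}$. This is negligible even for moments of order $p\asymp d$. It allows us to replace the small scales of the velocity by a diffusivity, and leads to the upper bound on $S_p$ in Theorem \ref{Decay}.
\item In a spatially linear flow, a Gaussian blob remains Gaussian and its covariance matrix performs a diffusion (see \cite{BF99}). By means of Hermite expansions, we show that the moments of Gaussian averages of the \textit{rough} scalar are approximate supersolutions for such a matrix diffusion. This yields the matching lower bound in Theorem \ref{Growth}.
\end{enumerate}

Section \ref{Prel} contains the definition of the model and some elementary tools. We state our results in Section \ref{Results} and prove them in Section \ref{Proofs}. The finiteness of the moments of $\theta$ is checked in Appendix \ref{App}.

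\section{Preliminaries}\label{Prel}
\subsection{The Kraichnan model}
\noindent\underline{\textit{The velocity field.}}
For a finite measure $v$ on $(0,\infty)$, we set
\[
\psi_v(q):=\int e^{-\lambda q}\,v(\dd\lambda),\qquad
Q_v(x):=\frac1{d-1}\iint e^{ik\cdot x}P_k\,g_{2\lambda I}(k)\,\dd k\,v(\dd\lambda).
\]
Since $\tr P_k=d-1$ and $P_k\preceq I$, we have
\begin{equation}\label{Trace}
\tr Q_v(x-y)=\psi_v(|x-y|^2),\qquad Q_v(x-y)\preceq\frac{\psi_v(|x-y|^2)}{d-1}\,I,
\end{equation}
where the inequality is one between positive-definite kernels. We shall compute It\^o drifts with the first relation and bound quadratic variations with the second. For an infrared cut-off $\mu>0$, let
\[
w(\dd\lambda):=\frac{\alpha}{\Gamma(1-\alpha)}\lambda^{-1-\alpha}e^{-\mu/\lambda}\,\dd\lambda .
\]
The velocity $U$ is the Wiener field with spatial covariance $Q_w$. Integrating over $\lambda$ shows that its spectral density is a multiple of $(|k|^2+4\mu)^{-d/2-\alpha}P_k$, which is the usual incompressible Kraichnan spectrum. The function $D(q):=\psi_w(0)-\psi_w(q)$ is increasing, and
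\begin{equation}\label{Dbound}
D(q)\le q^\alpha\quad(q\ge0),\qquad D(q)\ge cq^\alpha\quad(q\le1/\mu).
\end{equation}

\head{Kernels and particles.}
We use the following facts from \cite[Section 3]{LR02}. There are random Markov kernels $K_{t,t'}$, measurable with respect to the increments of $U$ on $[t,t']$, such that $K_{t,t'}K_{t',t''}=K_{t,t''}$. They are the conditional transition kernels, given $U$, of a weak solution of $\dd z=U(\dd t,z)$. Their law inherits the symmetries of $U$. By \textit{particles} we mean such solutions, conditionally independent given $U$ and their starting points. By \eqref{Trace}, the squared distance $q=|z-z'|^2$ between two particles satisfies
\begin{equation}\label{Pair}
\dd q=2D(q)\,\dd t+\dd M,\qquad \dd\langle M\rangle\le\frac{8\,qD(q)}{d-1}\,\dd t ,
\end{equation}
for a continuous martingale $M$.

\head{The stationary scalar.}
Let $F$ be a scalar Wiener field, independent of $U$, whose spatial covariance $\chi$ is a nonzero radial positive-definite Schwartz function. The following statement is proved in Appendix \ref{App}.
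\begin{Prop}\label{Moments}
The integral $\theta(x):=\int_0^\infty K_{0,t}F(\dd t)(x)$ converges in $L^p(\Prob)$ for every $p<\infty$.
\end{Prop}
Equation \eqref{SPDE} is solved by the adjoints of the kernels, and by incompressibility these have the law of the time-reversed kernels (see \cite{LR02,DGP25}). Hence $\theta$ is distributed as the value at a fixed time of the stationary solution $(\theta_t)$, which satisfies, for every Schwartz function $\varphi$,
\begin{equation}\label{Ito}
\dd\langle\theta_t,\varphi\rangle=-\langle U(\dd t)\cdot\nabla\theta_t,\varphi\rangle+\tfrac12\langle Q_w(0):\nabla^2\theta_t,\varphi\rangle\,\dd t+\langle F(\dd t),\varphi\rangle .
\end{equation}
Splitting the integral at time $t$ gives
\begin{equation}\label{Markov}
\theta=K_{0,t}\theta'+\theta'',\qquad \|\theta''(x)\|_p\le\sqrt{p\chi(0)t}\quad(p\ge2),
\end{equation}
where $\theta'$ is a copy of $\theta$ independent of $K_{0,t}$.

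\head{Scaling.} If lengths are measured in units of $r$ and times in units of $r^\gamma$, we obtain the same model with $\mu$ replaced by $\mu r^2$, and with another function $\chi$. At small scales we may therefore take $\mu$ as small as we like.

\subsection{Isotropic fields and Hermite expansions}
Let $p=sd$, where $s>0$ is fixed. We call a measurable random field $\vartheta$ \textit{isotropic} if its law is invariant under all isometries of $\R^d$ and $\vartheta(0)\in L^p(\Prob)$. Such a field is continuous in $L^p(\Prob)$. We write
\[
\osc_\vartheta(r):=\|\vartheta(r\be)-\vartheta(0)\|_p .
\]
Two points at distance at most $2R$ are both at distance $R$ from some third point. Therefore
\begin{equation}\label{Osc}
\osc_\vartheta(r)\le(2+r/R)\osc_\vartheta(R),\qquad r,R>0 .
\end{equation}
Let $\omega$ be uniform on the unit sphere. If $\vartheta$ is differentiable, the law of $\nabla\vartheta(0)$ is rotation invariant. Since $\|\omega_1\|_{p}\ge c$, this gives
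\begin{equation}\label{Grad}
\|\nabla\vartheta(0)\|_p\le C\|\partial_\be\vartheta(0)\|_p .
\end{equation}

\begin{Lem}\label{Hermite}
Let $j\ge0$ be an integer.
\begin{enumerate}[label=\rm(\roman*)]
\item If $S\succeq\delta I$ and $h\in L^2(g_S)$, then $|\nabla^j(h*g_S)(0)|\le\sqrt{j!}\,\delta^{-j/2}\|h\|_{L^2(g_S)}$.
\item If $\mathbf T$ is a $j$-linear map from $\R^d$ to a Euclidean space, then $\|\mathbf T[\omega,\dots,\omega]\|_{L^2(\omega)}\le(j/d)^{j/4}|\mathbf T|$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Rodrigues' formula, $\nabla^j(h*g_S)(0)=(S^{-1/2})^{\otimes j}\E[h(S^{1/2}X)H_j(X)]$, where $X$ is a standard Gaussian vector and $H_j$ is the $j$-th Hermite tensor. The projection of $h(S^{1/2}X)$ on the $j$-th Wiener chaos has squared norm $|\E[h(S^{1/2}X)H_j(X)]|^2/j!$, which proves (i). For (ii), the operator norm of the second moment matrix of $\omega^{\otimes j}$ is at most its Hilbert--Schmidt norm, which equals $(\E\omega_1^{2j})^{1/2}\le(j/d)^{j/2}$.
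\end{proof}

\subsection{Moment bounds for martingales}
For continuous martingales and $j\ge2$, both Burkholder--Davis--Gundy (BDG) inequalities hold in $L^j$ with constant $C\sqrt j$, see \cite{BY82}. We also need the following estimate.
\begin{Lem}\label{Mart}
Let $Y$ be a continuous local martingale in $\R^d$ with $\dd\langle Y\rangle\preceq\frac1{d-1}(a_t|Y|^2+b_t)I\,\dd t$, where $a,b\ge0$ and $a$ is deterministic. For $j\ge2$ and $\eta:=\frac{d+j-2}{d-1}$,
\[
\|Y_t\|_j^2\le\exp\Big(\eta\int_{t_0}^ta\Big)\Big(\|Y_{t_0}\|_j^2+\eta\int_{t_0}^t\|b\|_{j/2}\Big).
\]
\end{Lem}
\begin{proof}
The drift of $|Y|^j$ is at most $\frac j2\eta|Y|^{j-2}(a|Y|^2+b)$. We localize, and apply the inequalities of H\"older and Gronwall.
\end{proof}
Finally, the unit sphere contains a $\frac12$-net $\mathcal N$ with at most $5^d$ points. Every linear map $A$ on $\R^d$ satisfies
\begin{equation}\label{Net}
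\|A\|_{\op}\le2\max_{v\in\mathcal N}|Av| .
\end{equation}
In particular, if $A$ is random and $j\ge d$, the $L^j$ norm of $\|A\|_{\op}$ is at most $10\sup_{|v|=1}\|Av\|_j$.

\section{Main results}\label{Results}
\subsection{The Balkovsky--Lebedev formula}\label{SecBL}
For real $p>0$, we define the lower and upper scaling exponents of the stationary scalar by
\[
\zeta^-_p:=\liminf_{r\to0}\frac{\log S_p(r)}{\log r},\qquad \zeta^+_p:=\limsup_{r\to0}\frac{\log S_p(r)}{\log r}.
\]
The cut-off $\mu$ and the covariance $\chi$ may depend on $d$ in an arbitrary way.
\begin{Thm}\label{Main}
For every $\alpha\in(0,1)$, every $S<\infty$ and both choices of sign,
\[
\lim_{d\to\infty}\ \sup_{0<p\le Sd}\Big|\frac{\zeta^\pm_p}{d}-\cZ\Big(\frac pd\Big)\Big|=0,
\]
where $\cZ$ is defined in \eqref{BL}.
\end{Thm}
\begin{Cor}\label{LogNormal}
For every $0<h<1-\alpha$,
\[
\lim_{d\to\infty}\frac1d\liminf_{r\to0}\frac{\log\Prob\big(|\theta(r\be)-\theta(0)|>r^h\big)}{\log r}=\frac{(1-\alpha-h)^2}{4\alpha},
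\]
and the same holds with $\limsup$ in place of $\liminf$.
\end{Cor}
\begin{Rem}
\begin{enumerate}[label=\textbf{(\alph*)}]
\item With $\zeta_2=\gamma$ and $p_c=ds_c=d\zeta_2/(2(2-\zeta_2))$, the quantity $d\,\cZ(p/d)$ equals $\frac{\zeta_2}4(2p-p^2/p_c)$ for $p\le p_c$ and $\zeta_2p_c/4$ for $p\ge p_c$. This is the form in which the formula appears in \cite{BL98}.
\item The limit $r\to0$ is taken first, in fixed dimension, and the theorem determines the exponents up to $o(d)$. It does not address the $1/d$ correction at fixed $p$, nor the limit $p\to\infty$ at fixed $d$.
\end{enumerate}
\end{Rem}

\subsection{Gram determinants of particle configurations}\label{SecGram}
Let $z^0,\dots,z^k$ be particles with affinely independent starting points. We write $X_t\in\R^{k\times d}$ for the matrix with rows $z^j_t-z^0_t$, and $v_t:=\det(X_tX_t^T)^{1/(2k)}$.
\begin{Thm}\label{Gram}
There is $\eps=\eps(\alpha)>0$ such that the following holds for large $d$ and $1\le k\le\sqrt d$. Almost surely $v_t>0$ for all $t$, and for $0<t\le\mu^{-\gamma/2}$,
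\[
\Prob\Big(\inf_{t'\ge t}v_{t'}\le\eps(2t)^{1/\gamma}\Big)\le e^{-kd/4}.
\]
\end{Thm}

\subsection{Decay of increments}\label{SecDecay}
The next result concerns the unforced dynamics. It assumes no regularity of the initial field.
\begin{Thm}\label{Decay}
Fix $s>0$ and $\ell\ge1$, and let $p=sd$. There is $R=d^{\ell+o(1)}$ such that, for large $d$, for $\mu\le1/(dR^2)$ and for every isotropic field $\vartheta$ independent of $U$,
\[
\osc_{K_{0,R^\gamma}\vartheta}(1)\le d^2R^{-(1-\alpha-\alpha s)}\osc_\vartheta(R).
\]
\end{Thm}

\subsection{Growth of coarse-grained gradients}\label{SecGrowth}
For the stationary scalar and $p=sd$, we set
\[
H(\tau):=\|\partial_\be(\theta*g_{\tau I})(0)\|_p,\qquad\tau>0 .
\]
\begin{Thm}\label{Growth}
Fix $0<s<s_c$. There is $C_0=C_0(\alpha,s)>1$ with the following property. Let $T\ge1$, $\delta:=1/(2C_0T)$ and $\rho:=C_0Te^{T/\alpha}$. If $d\ge d_0(\alpha,s,T)$ and $\mu\le d^{-2}$, then, for every $\chi$,
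\[
H(\delta)\ge\tfrac12e^{(1+s)T/2}H(\rho).
\]
\end{Thm}
\begin{Rem}
The proof explains the value of $s_c$. In suitable time units, the mean variance of a cloud of particles grows at rate $1/\alpha$. Under the change of measure associated with the moment of order $sd$, the strain multiplies squared lengths at a rate of up to $1+2s$. The cloud stays comparable to a round one as long as $1+2s<1/\alpha$, that is, $s<s_c$.
\end{Rem}

\section{Proofs of main results}\label{Proofs}
\subsection{Proofs of Section \ref{SecBL}}
We deduce these results from Theorems \ref{Decay} and \ref{Growth}, which are proved independently below.

\subsubsection*{Proof of Theorem \ref{Main}}
\noindent\underline{\textit{Step 1: lower bound on the exponents.}}
Fix $0<s<s_c$ and $\ell\ge1$, and let $p=sd$. Put $h:=1-\alpha-\alpha s-2\log d/\log R$. By \eqref{Markov}, scaling and Theorem \ref{Decay}, for all sufficiently small $r$,
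\[
\osc_\theta(r)\le R^{-h}\osc_\theta(Rr)+C_dr^{1-\alpha}.
\]
Since $h<1-\alpha$ and $\osc_\theta$ is bounded, iteration gives $\osc_\theta(r)\le C_dr^h$ for small $r$. Hence $\zeta_p^-\ge ph$. Letting $d\to\infty$ and then $\ell\to\infty$, we obtain $\liminf_d\zeta^-_{sd}/d\ge\cZ(s)$.

\head{Step 2: upper bound on the exponents.}
We keep $s<s_c$. The function $H$ is non-increasing by Minkowski's inequality. It is also positive, because for $\varphi=\partial_\be g_{\tau I}$ the source gives the stationary process \eqref{Ito} a nonzero quadratic variation. By scaling and Theorem \ref{Growth}, $H(\delta\tau)\ge\frac12e^{(1+s)T/2}H(\rho\tau)$ for all sufficiently small $\tau$. Iterating, we find for small $r$
\[
H(r^2)\ge c_dr^{-\eta},\qquad \eta:=\frac{(1+s)T-2\log2}{T/\alpha+\log(2C_0^2T^2)} .
\]
On the other hand, \eqref{Osc} gives
\[
H(r^2)\le\int|\partial_\be g_{r^2I}(x)|\osc_\theta(|x|)\,\dd x\le C_dr^{-1}\osc_\theta(r).
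\]
Thus $\zeta^+_p\le p(1-\eta)$ for large $d$. Since $\eta\to\alpha(1+s)$ as $T\to\infty$, we conclude that $\zeta^\pm_{sd}/d\to\cZ(s)$ for $s<s_c$.

\head{Step 3: the plateau.}
Let $p'<p$ and $\eps\in(0,1)$. By H\"older's inequality and Proposition \ref{Moments}, $S_p(r)/S_{p'}(r)^{1-\eps}$ is bounded in $r$. Hence $\zeta_p^\pm$ are non-decreasing in $p$, and they are non-negative. In particular, $\liminf_d\zeta^-_{sd}/d\ge\cZ(s_c)$ for $s\ge s_c$. Next, $\log S_p(r)$ is convex in $p$, so that for $p_1<p_2<p$,
\[
\zeta^+_p\le\zeta^+_{p_2}+\frac{p-p_2}{p_2-p_1}\big(\zeta^+_{p_2}-\zeta^-_{p_1}\big).
\]
We take $p_i=s_id$ with $s_1<s_2<s_c$, let $d\to\infty$, and then let $s_1,s_2\uparrow s_c$. As $\cZ'(s_c)=0$, this gives $\limsup_d\zeta^+_{sd}/d\le\cZ(s_c)$. We have proved pointwise convergence of monotone functions to a continuous limit, and such convergence is uniform on bounded intervals. \qed

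\subsubsection*{Proof of Corollary \ref{LogNormal}}
We choose $r_d\to0$ such that the ratio in the statement, evaluated at $r_d$, is within $1$ of its $\liminf$ (or exceeds $d^2$ if the latter is infinite). We also require that $\log S_{sd}(r_d)/\log r_d\in[\zeta^-_{sd}-1,\zeta^+_{sd}+1]$ for the first $d$ positive rationals $s$. Let $a_d:=d\log(1/r_d)$ and $Y_d:=\log|\theta(r_d\be)-\theta(0)|/\log(1/r_d)$. By Theorem \ref{Main} and convexity,
\[
a_d^{-1}\log\E e^{sa_dY_d}\longrightarrow-\cZ(s),\qquad s>0 .
\]
The limit is differentiable and strictly convex on $(0,s_c)$. By the one-sided G\"artner--Ellis theorem \cite{PS75}, it follows that $a_d^{-1}\log\Prob(Y_d>-\cZ'(s))\to s\cZ'(s)-\cZ(s)=-\alpha s^2$ for $s$ in this interval. It remains to take $s=(1-\alpha-h)/(2\alpha)$. The argument for the $\limsup$ is the same. \qed

\subsection{Proofs of Section \ref{SecGram}}
\subsubsection*{Proof of Theorem \ref{Gram}}
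We condition on the starting points and work up to the first zero of $\det G$, where $G:=XX^T$. Let $\phi$ be an auxiliary scalar Gaussian field with covariance $\psi_w(|x-y|^2)$. Let $\Gamma$ be the covariance matrix of $(\phi(z^j)-\phi(z^0))_{1\le j\le k}$ at the current positions, and $\mathcal T:=\tr(G^{-1}\Gamma)$.

\head{Step 1: a supermartingale.}
The function $y(X)=\frac12\log\det(XX^T)$ has gradient $G^{-1}X$. Writing $\Pi=X^TG^{-1}X$ for the projection on the row space of $X$, its second derivative in a direction $Y$ is
\[
\tr(G^{-1}YY^T)-\tfrac12\big|G^{-1/2}(YX^T+XY^T)G^{-1/2}\big|^2\ \ge\ \tr(G^{-1}YY^T)-2\tr(G^{-1}Y\Pi Y^T).
\]
By \eqref{Trace}, the drift of $y(X_t)$ is therefore at least $(\frac12-\frac k{d-1})\mathcal T$, and $\dd\langle y\rangle\le\mathcal T\dd t/(d-1)$. Put $b:=kd/4$ and $Z:=v^{-b}=e^{-dy/4}$. The drift of $Z$ is at most
\[
-\frac d4\Big(\frac12-\frac k{d-1}-\frac d{8(d-1)}\Big)\mathcal TZ\le-\frac d{16}\mathcal TZ .
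\]
Thus $Z$ is a positive supermartingale, and $v$ never vanishes.

\head{Step 2: a lower bound for $\mathcal T$.}
Let $G=AA^T$ and $\Gamma=A'A'^T$ be the Cholesky factorizations. Then $h_j:=A_{jj}$ is the distance from $z^j$ to the affine hull of $z^0,\dots,z^{j-1}$, and $v=(h_1\cdots h_k)^{1/k}$. Likewise, $(A'_{jj})^2$ is the conditional variance of $\phi(z^j)-\phi(z^0)$ given the previous differences.

Let $z^*$ be the mirror image of $z^j$ with respect to that affine hull. The variable $\phi(z^j)-\phi(z^*)$ is independent of $\phi(z^0),\dots,\phi(z^{j-1})$. It has variance $2D(4h_j^2)$, and covariance $D(4h_j^2)$ with $\phi(z^j)$. Hence $(A'_{jj})^2\ge D(4h_j^2)/2$. By \eqref{Dbound} and the inequality of arithmetic and geometric means,
\[
\mathcal T=|A^{-1}A'|^2\ge\sum_j\frac{D(4h_j^2)}{2h_j^2}\ge c\sum_j\big(h_j^{-\gamma}-\mu^{\gamma/2}\big)\ge ck\big(v^{-\gamma}-\mu^{\gamma/2}\big).
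\]

\head{Step 3: conclusion.}
The function $u(t):=\E Z_t$ is non-increasing. By Jensen's inequality, $u'\le-cb(u^{1+\gamma/b}-\mu^{\gamma/2}u)$ almost everywhere. So $\eta:=u^{-\gamma/b}$ is non-decreasing and satisfies $\eta'\ge c(1-\mu^{\gamma/2}\eta)$. It follows that $\E Z_t\le(ct)^{-b/\gamma}$ for $t\le\mu^{-\gamma/2}$. By the maximal inequality for supermartingales, the probability in the statement is at most $(\eps(2/c)^{1/\gamma})^b$, which is at most $e^{-b}$ for small $\eps$. \qed

\subsection{Proofs of Section \ref{SecDecay}}
In this section, constants may depend on $\alpha$, $s$ and $\ell$.

\subsubsection*{A smooth model with a moving cut-off}
We set
\[
N:=(\log d)^{1+\alpha/2},\quad T:=(\log d)^{\alpha/4},\quad J:=\Big\lfloor\frac{\gamma\ell\log d}T\Big\rfloor,\quad t_1:=2e^{JT},\quad R:=t_1^{1/\gamma}.
\]
Then $R=d^{\ell+o(1)}$, and
\begin{equation}\label{Param}
\log d=o(N),\qquad N^{1-\alpha}T=o(\log d),\qquad \log N=o(T).
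\end{equation}
For $1\le t\le t_1$, let $\Lambda_t:=Nt^{-2/\gamma}$. We realize $U=U^<+U^>$ as a sum of independent fields, whose covariances at time $t$ correspond to the restrictions of $w$ to $(0,\Lambda_t]$ and to $(\Lambda_t,\infty)$. Let
\[
\psi_t(q):=\int_0^{\Lambda_t}e^{-\lambda q}w(\dd\lambda),\qquad\kappa_t:=w((\Lambda_t,\infty)),\qquad D_t:=\psi_w(0)-\psi_t .
\]
Since $\mu\le\Lambda_t$, direct integration gives
\begin{equation}\label{Cut}
\begin{gathered}
\kappa_t\asymp N^{-\alpha}t^{2\alpha/\gamma},\qquad|\psi_t'|\le CN^{1-\alpha}/t,\qquad|\psi_t''|\le CN^2,\\
\max(D(q),\kappa_t)\le D_t(q)\le q^\alpha+\kappa_t,\qquad D_t'=|\psi_t'|\le D' .
\end{gathered}
\end{equation}
A \textit{smooth particle} is a solution of
\begin{equation}\label{Smooth}
\dd z=U^<(\dd t,z)+\sqrt{\kappa_t/d}\;\dd B,
\end{equation}
where $B$ is an independent standard Brownian motion. This equation generates a smooth flow \cite{Ku90}. We denote by $L_{t,t'}$ its transition kernels given $U^<$; they arise from $K$ by filtering, as in \cite{LR04}. We write $\E_B$ for the expectation over the Brownian motions of one or several smooth particles.

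Two smooth particles with independent Brownian motions satisfy \eqref{Pair} with $D_t$ in place of $D$. For $2\le j\le Cd$, It\^o's formula then shows that $u=\|q\|_j$ obeys $u'\le C(u^\alpha+\kappa_t)$. If they start from the same point, at any time after $1$, we obtain
\begin{equation}\label{Rich}
\|z_t-z_t'\|_j\le Ct^{1/\gamma}.
\end{equation}
In the same way, two particles of the original model that start at distance $1$ at time $0$ satisfy $\|z_1-z_1'\|_p\le C$.

The first lemma states that the small scales of the velocity can be averaged out.
\begin{Lem}\label{Replace}
Under the assumptions of Theorem \ref{Decay},
\[
\|K_{0,t_1}\vartheta(0)-K_{0,1}L_{1,t_1}\vartheta(0)\|_p\le d^{-\ell}\osc_\vartheta(R).
\]
\end{Lem}
\begin{proof}
The difference is an isotropic field. By continuity in $L^p$, it suffices to bound its average over an arbitrary ball. We start $n:=\lceil d^{2\ell+3}\rceil$ particles $z^i$ at time $0$ from independent uniform points of this ball.

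Let $\mathcal G_t$ be generated by $\vartheta$, by the whole field $U^<$, and by the velocity and the particles up to time $t$. Then $U^>$ has independent increments with respect to $(\mathcal G_t)_{t\ge1}$. By L\'evy's theorem, $\beta^i_t:=\int_1^tU^>(\dd t',z^i_{t'})$ is a Brownian motion with covariance $(\kappa_t/d)I\,\dd t$, independent of $\mathcal G_1$. Thus each $z^i$, taken alone, is a smooth particle. By It\^o's representation theorem,
\[
\vartheta(z^i_{t_1})-L_{1,t_1}\vartheta(z^i_1)=M^i_{t_1},\qquad M^i_t=\int_1^th^i\cdot\dd\beta^i,
\]
for some $\mathcal G_t$-adapted processes $h^i$. The average we have to bound is the conditional expectation of $\bar M_{t_1}:=\frac1n\sum_iM^i_{t_1}$ given $(U^<,U^>,\vartheta)$. So it is enough to bound $\|\bar M_{t_1}\|_p$.

We first note that $M^i_{t_1}=\E_B[\vartheta(z^i_{t_1})-\vartheta(z'_{t_1})]$, where $z'$ is a new smooth particle started from $z^i_1$. Integrating first over $\vartheta$ and using \eqref{Osc} and \eqref{Rich}, we find that for every event $E$ determined by the particles,
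\begin{equation}\label{Single}
\|\mathbf 1_EM^i_{t_1}\|_p\le C\,\Prob(E)^{1/(2p)}\osc_\vartheta(R).
\end{equation}

Let $k:=\lfloor\sqrt d\rfloor$, and let $\varsigma$ be the first time $t\ge1$ at which some particle has $k$ others within distance $\eps t^{1/\gamma}$. By Hadamard's inequality, these $k+1$ particles then have $v_t\le\eps t^{1/\gamma}$. Theorem \ref{Gram} and a union bound over tuples and dyadic time intervals give
\begin{equation}\label{Bad}
\Prob(\varsigma\le t_1)\le n^{k+1}(1+\log_2t_1)e^{-kd/4}\le e^{-d^{3/2}/5}.
\end{equation}

Next we bound the correlation of $U^>$ at distant points. Inserting $|\xi|^{-2}=\int_0^\infty e^{-a|\xi|^2}\dd a$ in the projection $P_\xi$, we get
\[
(d-1)Q_{\delta_\lambda}(x)=e^{-\lambda|x|^2}I-\frac12\int_0^1y^{d/2-1}(I-2\lambda y\,xx^T)e^{-\lambda y|x|^2}\dd y .
\]
Using $(1+2a)e^{-a}\le2e^{-a/2}$ and splitting the integral at $y=\frac12$ gives $d\|Q_{\delta_\lambda}(x)\|_{\op}\le4e^{-\lambda|x|^2/4}+2^{1-d/2}$. Let $\varrho_{ij}\le1$ be the operator norm of $\dd\langle\beta^i,\beta^j\rangle/\dd t$ divided by $\kappa_t/d$. If $|z^i-z^j|\ge\eps t^{1/\gamma}$, then, by \eqref{Param},
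\[
\varrho_{ij}\le4e^{-\eps^2N/4}+2^{1-d/2}\le1/n .
\]
Before time $\varsigma$ we therefore have $\sum_j\varrho_{ij}\le k+1$ for every $i$, and
\[
\dd\langle\bar M\rangle\le\frac1{n^2}\sum_{i,j}\varrho_{ij}\frac{\kappa_t}d\,\frac{|h^i|^2+|h^j|^2}2\,\dd t\le\frac{k+1}n\cdot\frac1n\sum_i\dd\langle M^i\rangle .
\]
The two BDG inequalities and \eqref{Single} yield
\[
\|\bar M_{t_1\wedge\varsigma}\|_p\le Cp\sqrt{k/n}\,\osc_\vartheta(R)\le Cd^{-\ell-1/4}\osc_\vartheta(R).
\]
By \eqref{Single} and \eqref{Bad}, the event $\{\varsigma\le t_1\}$ contributes at most $Ce^{-c\sqrt d}\osc_\vartheta(R)$ to $\|\bar M_{t_1}\|_p$.
\end{proof}

The second lemma gives the sharp growth rate of gradients in the smooth model. A single tangent vector may grow much faster than this rate. The point is that only the mean tangent vector of the cloud is felt by an isotropic field.
\begin{Lem}\label{Block}
Let $\mu\le1/d$. Let $\vartheta$ be a smooth isotropic field whose gradient has moments of all orders, independent of the restriction of $U^<$ to $[1,e^T]$. Then
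\[
\|\partial_\be L_{1,e^T}\vartheta(0)\|_p\le N^Ce^{\alpha(1+s)T/\gamma}\,\|\partial_\be\vartheta(0)\|_p .
\]
\end{Lem}
\begin{proof}
Let $z$ solve \eqref{Smooth} with $z_1=0$, and let $m$ be its derivative with respect to the starting point in the direction $\be$. Thus $\dd m=\partial_mU^<(\dd t,z)$ and $m_1=\be$. Primes denote a copy with the same $U^<$ and an independent Brownian motion. We put
\[
\bar z=\E_Bz,\quad\bar m=\E_Bm,\quad\tilde z=z-\bar z,\quad\tilde m=m-\bar m,\quad x=z-z',\quad q=|x|^2 .
\]
We write $X=O_*(a)$ if $\|(\E_B|X|^j)^{1/j}\|_{jd}\le a\,d^{o(1)}$ for every fixed $j\ge2$, uniformly for times in $[1,e^T]$. By H\"older's inequality such bounds can be multiplied. By \eqref{Param} and \eqref{Cut}, each of $N$, $e^T$ and $\exp\int_1^{e^T}\sup|\psi_t'|\,\dd t$ is $d^{o(1)}$.

\head{Step 1: concentration with respect to $B$.}
By \eqref{Trace}, $\dd\langle m\rangle\preceq\frac2{d-1}|\psi_t'(0)||m|^2I\,\dd t$. Lemma \ref{Mart} gives $m=O_*(1)$, and \eqref{Rich} gives $x,\tilde z=O_*(1)$.

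Let $(Y,Y^{(2)})$ be the derivative of $(z,m)$ with respect to a displacement of $z$ at an earlier time, in a unit direction $v$. It starts from $(v,0)$ and solves
\[
\dd Y=\partial_YU^<(\dd t,z),\qquad\dd Y^{(2)}=\partial_{Y^{(2)}}U^<(\dd t,z)+\partial_m\partial_YU^<(\dd t,z).
\]
We have $\dd\langle Y^{(2)}\rangle\preceq\frac C{d-1}(|\psi_t'(0)||Y^{(2)}|^2+N^2|m|^2|Y|^2)I\,\dd t$. By Lemma \ref{Mart} and \eqref{Net}, the operator norm of $v\mapsto(Y,Y^{(2)})$ is at most $d^{o(1)}$ in every $L^{jd}$. Because of the factor $\sqrt{\kappa_t/d}$ in \eqref{Smooth}, the Malliavin derivative of $(z,m)$ with respect to $B$ then has operator norm $O_*(d^{-1/2})$.

We apply, conditionally on $U^<$, the Gaussian Poincar\'e inequality in $L^j$, which bounds $\|X-\E X\|_j$ by $C\sqrt j$ times the $L^j$ norm of the gradient of $X$ (see \cite{Pi86}). It shows that
\begin{equation}\label{Conc}
X-\E_BX=O_*(d^{-1/2})\quad\text{for every scalar product $X$ of two of the vectors }m,\,m',\,\bar m,\,\tilde z,\,\tilde z' .
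\end{equation}
In particular, $\tilde z\cdot\tilde z'$, $\tilde m\cdot\tilde z'$, $\tilde m\cdot\tilde m'$ and $m\cdot m'-|\bar m|^2$ are $O_*(d^{-1/2})$.

\head{Step 2: the shape of the cloud.}
Let $\hat q$ solve $\dd\hat q/\dd t=2D_t(\hat q)$ with $\hat q_1=0$. We claim that
\begin{equation}\label{Shape}
q-\hat q=O_*(d^{-1/4}),\qquad m\cdot x=O_*(d^{-1/4}),\qquad\tilde m\cdot\tilde z=O_*(d^{-1/4}).
\end{equation}
Put $\bar q:=\E_Bq$ and $y:=\E_B[m\cdot x]=\E_B[\tilde m\cdot\tilde z]$. By It\^o's formula and \eqref{Trace},
\begin{align*}
\dd\bar q&=2\E_B[D_t(q)]\,\dd t+4\E_B[\tilde z\cdot U^<(\dd t,z)],\\
\dd y&=-2\E_B[\psi_t'(q)\,m\cdot x]\,\dd t+\E_B[\tilde z\cdot\partial_mU^<(\dd t,z)]+\E_B[\tilde m\cdot U^<(\dd t,z)].
\end{align*}
The derivative of $\psi_t(|z-z'|^2)$ along $m$ in $z$ and along $m'$ in $z'$ is
\[
\Gamma:=-2\psi_t'(q)\,m\cdot m'-4\psi_t''(q)(m\cdot x)(m'\cdot x)=O_*(1).
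\]
Since $\tilde z$ and $\tilde m$ are centred, \eqref{Trace} bounds the rates of quadratic variation of the three martingale terms by
\[
-\frac{16}{d-1}\E_B[\tilde z\cdot\tilde z'\,D_t(q)],\qquad\frac1{d-1}\E_B[\tilde z\cdot\tilde z'\,\Gamma],\qquad-\frac1{d-1}\E_B[\tilde m\cdot\tilde m'\,D_t(q)] .
\]
These are $O_*(d^{-3/2})$. By the BDG inequality in $L^{jd}$, the martingales are $O_*(d^{-1/4})$. By \eqref{Conc}, the drifts of $\bar q-\hat q$ and of $y$ are at most $2\sup|\psi_t'|$ times $|\bar q-\hat q|$ and $|y|$ respectively, in absolute value and up to $O_*(d^{-1/2})$. Gronwall's lemma gives $\bar q-\hat q,\,y=O_*(d^{-1/4})$. Together with \eqref{Conc}, this proves \eqref{Shape}.

\head{Step 3: the mean tangent vector.}
The process $\bar m$ is a martingale with $\dd\langle\bar m\rangle\preceq\frac1{d-1}\E_B[\Gamma]\,I\,\dd t$. By Steps 1 and 2,
\[
\E_B[\Gamma]=a_t|\bar m|^2+O_*(d^{-1/4}),\qquad a_t:=2|\psi_t'(\hat q_t)| .
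\]
Let $t_*:=1+N^{\alpha-1}$. By \eqref{Cut}, we have $\int_1^{t_*}a\le C$, $\hat q_{t_*}\ge c/N$ and $\hat q_t\le Ct^{2/\gamma}$. Moreover $a_t\le2D'(\hat q_t)\le\frac{\dd}{\dd t}\log D(\hat q_t)$, because $D_t\ge D$. With \eqref{Dbound}, we obtain
\[
\int_1^{e^T}a_t\,\dd t\le C+\log\frac{D(\hat q_{e^T})}{D(\hat q_{t_*})}\le\frac{2\alpha}\gamma T+\alpha\log N+C .
\]
Lemma \ref{Mart} with $j=p$, for which $\eta=1+s+O(1/d)$, now gives
\begin{equation}\label{Mean}
\|\bar m_{e^T}\|_p\le N^Ce^{\alpha(1+s)T/\gamma}.
\end{equation}

\head{Step 4: averaging over rotations.}
From now on all processes are evaluated at time $e^T$. Let $V:=\nabla\vartheta$ and $b:=\|\partial_\be\vartheta(0)\|_p$, and let $\|\cdot\|_{\vartheta}$ denote the $L^p$ norm with respect to $\vartheta$ alone. Then $\|v\cdot V(z)\|_\vartheta=|v|b$ for fixed $v,z$, and
\begin{equation}\label{Split}
\partial_\be L_{1,e^T}\vartheta(0)=\E_B[\bar m\cdot V(z)]+\E_B[\tilde m\cdot V(z)].
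\end{equation}
The first term has $\|\cdot\|_\vartheta$-norm at most $|\bar m|b$. For the second, we take $n:=\lfloor d^{1/8}\rfloor$ copies $(z_i,m_i)$ and use
\[
\big\|\E_B[\tilde m\cdot V(z)]\big\|_\vartheta\le\E_B\Big\|\frac1n\sum_i\tilde m_i\cdot V(z_i)\Big\|_\vartheta .
\]
Let $\Pi$ be the projection on the span of $\tilde z_1,\dots,\tilde z_n$, let $G$ be their Gram matrix, and let $\tau:=\hat q/2\ge c/N$. By \eqref{Conc} and \eqref{Shape}, $|G-\tau I|=O_*(nd^{-1/4})$. Since $\sum_j\tilde z_j\tilde z_j^T\succeq(\tau-|G-\tau I|)\Pi$, we have
\[
\tau|\Pi\tilde m_i|^2\le\sum_j(\tilde m_i\cdot\tilde z_j)^2+|G-\tau I|\,|\tilde m_i|^2=O_*(d^{-1/8}).
\]
So the components $\Pi\tilde m_i$ contribute $O_*(d^{-1/16})b$.

It remains to treat $m_i^\perp:=(I-\Pi)\tilde m_i$. A rotation $O$ of $\ker\Pi$, performed about $\bar z$, fixes every $z_i$. By isotropy, $\sum_im_i^\perp\cdot V(z_i)$ thus has the same law as $\sum_iOm_i^\perp\cdot V(z_i)$, and we may take $O$ Haar distributed. By concentration of measure on the rotation group \cite[Theorem 5.17]{Me19}, $\|O:A\|_p\le C\sqrt{p/d}\,|A|$ for every fixed matrix $A$. Here $A=\sum_iV(z_i)(m_i^\perp)^T$ satisfies $|A|^2\le|G'|\sum_i|V(z_i)|^2$, where $G'$ is the Gram matrix of the $\tilde m_i$. By Step 1, $|G'|=O_*(n^{1/2})$. Using \eqref{Grad}, we get
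\[
\Big\|\frac1n\sum_im_i^\perp\cdot V(z_i)\Big\|_\vartheta\le Cn^{-1/2}|G'|^{1/2}b=O_*(d^{-1/32})b .
\]
Hence \eqref{Split} has $\|\cdot\|_\vartheta$-norm at most $(|\bar m|+O_*(d^{-1/32}))b$, and the lemma follows from \eqref{Mean}.
\end{proof}

\subsubsection*{Proof of Theorem \ref{Decay}}
Truncation and convolution with a radial mollifier preserve isotropy, do not increase $\osc_\vartheta$, and approximate $\vartheta$ in $L^p$. We may therefore assume that $\vartheta$ and all its derivatives are bounded.

Consider smooth particles $z,z'$ started from $0$ at time $t_1/2$, and the tangent vector $m$ of $z$ started from $\be$. Bismut's formula (see \cite{EL94}), obtained by shifting $B$ and leaving $U^<$ unchanged, reads
\[
\partial_\be L_{t_1/2,t_1}\vartheta(0)=\E_B\big[(\vartheta(z_{t_1})-\vartheta(z'_{t_1}))\,\mathcal I\big],\qquad\mathcal I:=\frac2{t_1}\int_{t_1/2}^{t_1}\sqrt{d/\kappa_t}\;m\cdot\dd B .
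\]
By Lemma \ref{Mart}, $\|m\|_{2p}\le d^{o(1)}$. Also $\kappa_tt_1\asymp N^{-\alpha}R^2$ on this interval. The BDG inequality thus gives $\|\mathcal I\|_{2p}\le d^{1+o(1)}/R$. By \eqref{Osc} and \eqref{Rich},
\[
\|\partial_\be L_{t_1/2,t_1}\vartheta(0)\|_p\le d^{1+o(1)}R^{-1}\osc_\vartheta(R).
\]
We now cut $[1,t_1/2]$ into the $J$ intervals $[e^{jT},e^{(j+1)T}]$. Scaling maps each of them onto $[1,e^T]$, preserves the form of $\Lambda_t$, and replaces $\mu$ by a number not exceeding $\mu R^2\le1/d$. So Lemma \ref{Block} can be applied $J$ times. Since $N^{CJ}=d^{o(1)}$ by \eqref{Param},
\[
\|\partial_\be L_{1,t_1}\vartheta(0)\|_p\le d^{1+o(1)}R^{\alpha(1+s)-1}\osc_\vartheta(R).
\]
Two particles started at distance $1$ satisfy $\|z_1-z_1'\|_p\le C$. Hence the same bound holds for $\osc_{K_{0,1}L_{1,t_1}\vartheta}(1)$. We conclude by Lemma \ref{Replace}, as $d^{-\ell}=d^{o(1)}/R$. \qed

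\subsection{Proofs of Section \ref{SecGrowth}}
\subsubsection*{Comparison with a matrix diffusion}
Fix $0<2\delta<1<\rho$ and let $\Omega:=\{\Sigma:2\delta I\preceq\Sigma\preceq\rho I\}$. For $\Sigma\in\Omega$ and $m\in\R^d$, we write $\tau:=\tr\Sigma/d$ and
\[
\Phi(m,\Sigma):=\E|\partial_m(\theta*g_\Sigma)(0)|^p .
\]
This function is of class $C^2$. Further convolution decreases the $L^p$ norm of a stationary field, so that
\begin{equation}\label{Sandwich}
|m|H(\rho)\le\Phi(m,\Sigma)^{1/p}\le|m|H(\delta).
\end{equation}
Let $W$ be the traceless part of a $d\times d$ matrix of independent Brownian motions with variance $t/d$. For a smooth function $\beta$ on $\Omega$, let $\mathcal L$ be the generator of
\begin{equation}\label{Linear}
\dd m=\dd W\,m,\qquad\dd\Sigma=\dd W\,\Sigma+\Sigma\,\dd W^T+\big(\beta(\Sigma)I-d^{-2}\Sigma\big)\dd t .
\end{equation}
\begin{Lem}\label{Super}
Let $\mu\le d^{-2}$. There is a smooth function $\beta$, with $\beta(\Sigma)=\tau/\alpha+o(1)$ uniformly on $\Omega$, such that
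\[
\mathcal L\Phi\le Cp\,d^{-1/4}\,\Phi^{1-2/p}\,|m|^2H(\delta)^2,\qquad C=C(\alpha,s,\delta,\rho).
\]
\end{Lem}
\begin{proof}
By homogeneity we may take $|m|=1$. Let $\Theta:=\theta*g_\Sigma$, which is an entire function, and $f:=\partial_m\Theta$. Fields without an argument are evaluated at the origin. We write $\cE[X]:=\E[|f|^{p-2}X]$, and
\[
Z:=\|\nabla(\theta*g_{\delta I})\|_{L^2(g_{\Sigma-\delta I})}.
\]
By Lemma \ref{Hermite} (i), \eqref{Grad} and H\"older's inequality,
\begin{equation}\label{Zbound}
|\nabla^{j+1}\Theta|\le C^j\sqrt{j!}\,Z\quad(j\ge0),\qquad\cE[Z^2]\le C\Phi^{1-2/p}H(\delta)^2 .
\end{equation}
We shall use repeatedly that contracting two indices of a tensor with $I$, $\Sigma$ or $\Sigma^2$ multiplies its norm by at most $C\sqrt d$.

\head{Step 1: the generator.}
Let $M:=(\nabla\Theta)m^T+(\nabla^2f)\Sigma$, and let $M_0$ be its traceless part. The derivative of $\Theta$ with respect to $\Sigma$ is $\frac12\nabla^2\Theta$. Hence, along \eqref{Linear}, the martingale part of $f$ is $M:\dd W$, and its drift is
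\[
\frac\beta2\Delta f+\frac1{2d}\Delta\Delta_{\Sigma^2}f+\frac1d\Delta\partial_{\Sigma m}\Theta-\frac1{2d^2}\big(\Delta_\Sigma^2f+3\Delta_\Sigma f\big).
\]
All terms but the first two are $O(d^{-1/2}Z)$. Therefore
\begin{equation}\label{Gen}
\frac2p\mathcal L\Phi=\beta\,\cE[f\Delta f]+\frac1d\,\cE\big[f\Delta\Delta_{\Sigma^2}f+(p-1)|M_0|^2\big]+O\big(d^{-1/2}\cE[Z^2]\big).
\end{equation}

\head{Step 2: the stationarity equation.}
We write wave vectors as $k=\varrho\omega$ with $|\omega|=1$, and $P=P_k$. Up to a constant factor, the spectral measure of $U$ is $P\,\nu(\dd k)$, where
\[
\nu(\dd k):=(1+4\mu/\varrho^2)^{-d/2-\alpha}\varrho^{-1-2\alpha}\,\dd\varrho\,\dd\omega
\]
and $\dd\omega$ is the uniform probability measure. If $n$ is a derivative of $\Theta$, translation invariance gives the integration by parts formula
\begin{equation}\label{IBP}
(p-1)\cE[P\nabla f\cdot\nabla n]=-\cE[f\,P:\nabla^2n],\qquad P:\nabla^2=\Delta-\partial_\omega^2 .
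\end{equation}
We apply It\^o's formula to the $p$-th power of $|\langle\theta_t,\varphi\rangle|$ in \eqref{Ito}, with $\varphi=-\partial_mg_\Sigma$, and take expectations. The source gives a non-negative contribution. By stationarity and \eqref{IBP},
\begin{equation}\label{Hopf}
(p-1)\int\cE\big[|P\mathbf N(k)|^2-|P\nabla f|^2\big]\,\nu(\dd k)\le0,\qquad\mathbf N(k):=\langle e^{ik\cdot x}\nabla\theta,\varphi\rangle .
\end{equation}

\head{Step 3: Hermite expansion.}
Since $e^{ik\cdot x}g_\Sigma(x)=e^{-k\cdot\Sigma k/2}g_\Sigma(x-i\Sigma k)$, we have
\[
e^{k\cdot\Sigma k/2}\,\mathbf N(k)=\nabla f(i\Sigma k)+i(k\cdot m)\nabla\Theta(i\Sigma k)=\sum_{j\ge0}(i\varrho)^j\nabla n_j,
\]
where $n_0=f$ and
\[
n_j=\frac1{j!}\partial_{\Sigma\omega}^jf+\frac{\omega\cdot m}{(j-1)!}\partial_{\Sigma\omega}^{j-1}\Theta,\qquad j\ge1 .
\]
In particular $\nabla n_1=M\omega$. For $j\ge1$, both $\nabla n_j$ and $\nabla^2n_j$ are values at $(\omega,\dots,\omega)$ of $j$-linear maps of norm at most $C^jZ/\sqrt{j!}$, by \eqref{Zbound}. Lemma \ref{Hermite} (ii) gives
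\begin{equation}\label{nj}
\|\nabla n_j\|_{L^2(\omega)}+\|\nabla^2n_j\|_{L^2(\omega)}\le(Cd^{-1/4})^jZ .
\end{equation}
Let $E(k):=e^{-k\cdot\Sigma k}\mathbf 1_{\varrho\le\log d}$. We separate the real and imaginary parts of $\mathbf N$ and discard some squares, to obtain for every $k$
\[
|P\mathbf N|^2\ge E(k)\Big(|P\nabla f|^2+2P\nabla f\cdot\nabla(n_{\rm ev}-\varrho^2n_2)+\varrho^2|PM\omega|^2-2\varrho|M\omega||\nabla n_{\rm odd}|\Big).
\]
Here $n_{\rm ev}$ and $n_{\rm odd}$ are the sums of $(i\varrho)^jn_j$ over even $j\ge4$ and over odd $j\ge3$. For $\varrho\le\log d$, \eqref{nj} and $\|M\omega\|_{L^2(\omega)}=|M|/\sqrt d$ give
\[
\|P:\nabla^2n_{\rm ev}\|_{L^1(\omega)}\le C\varrho^4d^{-1/2}Z,\qquad p\varrho\,\big\||M\omega||\nabla n_{\rm odd}|\big\|_{L^1(\omega)}\le C\varrho^4d^{-1/4}Z^2 .
\]
By Lemma \ref{Hermite} (ii) and the Cauchy--Schwarz inequality, the terms $\partial_\omega^2f$, $\partial_\omega^2n_2$ and $(\omega\cdot m)\Delta\partial_{\Sigma\omega}\Theta$ are $O(d^{-1/2}Z)$ in $L^1(\omega)$. Moreover $E\le e^{-2\delta\varrho^2}$ and $1-E\le C\min(\varrho^2,1)$, so that all the errors are integrable in $\varrho$, uniformly in $d$. Inserting these bounds in \eqref{Hopf} and using \eqref{IBP}, we arrive at
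\begin{equation}\label{Almost}
\kappa\,\cE[f\Delta f]+\int\varrho^2E(k)\,\cE\big[f\Delta\partial_{\Sigma\omega}^2f+(p-1)|PM\omega|^2\big]\,\nu(\dd k)\le Cd^{-1/4}\cE[Z^2],
\end{equation}
where $\kappa:=\int(1-E)\,\dd\nu$.

\head{Step 4: averaging over directions.}
The expression $f\Delta\partial_{\Sigma\omega}^2f+(p-1)|PM\omega|^2$ is $O(Z^2)$ in $L^2(\omega)$, by Lemma \ref{Hermite} (ii) and because $\|M\omega\|_{L^4(\omega)}\le C|M|/\sqrt d$. Also $\|\omega\cdot\Sigma\omega-\tau\|_{L^2(\omega)}\le Cd^{-1/2}$. We may therefore replace $e^{-k\cdot\Sigma k}$ by $e^{-\tau\varrho^2}$ in the integral in \eqref{Almost}, at a cost $Cd^{-1/2}\cE[Z^2]$. Now
\[
\int\Delta\partial_{\Sigma\omega}^2f\,\dd\omega=\frac1d\Delta\Delta_{\Sigma^2}f,
\]
and
\[
\int|PM\omega|^2\dd\omega=\frac{|M|^2}d-\frac{(\tr M)^2+|M|^2+\tr(M^2)}{d(d+2)}=\frac{|M_0|^2}d+O\Big(\frac{Z^2}{d^2}\Big).
\]
With $\sigma:=\int_{\varrho\le\log d}\varrho^2e^{-\tau\varrho^2}\dd\nu$, we conclude that
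\begin{equation}\label{Final}
\kappa\,\cE[f\Delta f]+\frac\sigma d\,\cE\big[f\Delta\Delta_{\Sigma^2}f+(p-1)|M_0|^2\big]\le Cd^{-1/4}\cE[Z^2].
\end{equation}
Let $c_\alpha:=\int_0^\infty(1-e^{-\varrho^2})\varrho^{-1-2\alpha}\dd\varrho$. Since $\mu\le d^{-2}$, dominated convergence gives $\kappa=c_\alpha\tau^\alpha+o(1)$ and $\sigma=\alpha c_\alpha\tau^{\alpha-1}+o(1)$, uniformly on $\Omega$. We take $\beta:=\kappa/\sigma$. The lemma follows from \eqref{Gen}, \eqref{Final} and \eqref{Zbound}.
\end{proof}

\subsubsection*{Proof of Theorem \ref{Growth}}
In this proof $T$ is fixed as $d\to\infty$. The constants $c,C$ depend only on $\alpha$ and $s$, while the $o(\cdot)$ terms may also depend on $T$ and $C_0$. We may assume that $H(\delta)\le e^{(1+s)T/2}H(\rho)$, since otherwise there is nothing to prove. Then \eqref{Sandwich} and Lemma \ref{Super} give $\mathcal L\Phi\le o(p)\Phi$ on $\Omega$.

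We run \eqref{Linear} from $(\be,I)$ and let $\varsigma$ be the time at which $\Sigma$ reaches $\partial\Omega$. The process $m$ is defined for all times, and $|m|$ is a geometric Brownian motion with $\E|m_T|^p=e^{p(1+s)T/2+o(p)}$. Let $\Q$ be the probability measure with density $|m_T|^p/\E|m_T|^p$. By optional stopping and \eqref{Sandwich},
\[
H(\delta)^p\ge\Phi(\be,I)\ge e^{-o(p)}\,\E\big[\Phi(m_T,\Sigma_T)\mathbf 1_{\varsigma>T}\big]\ge e^{p(1+s)T/2-o(p)}H(\rho)^p\,\Q(\varsigma>T).
\]
It thus suffices to prove that $\Q(\varsigma>T)\ge\frac12$ for a suitable $C_0$.

By Girsanov's theorem, under $\Q$ the process $W$ acquires the drift $s(mm^T/|m|^2-I/d)$, whose operator norm is at most $s$. Up to time $\varsigma\wedge T$, the process $\tau$ therefore has drift $\tau/\alpha+o(1)$ and quadratic variation $o(1)$. So, with $\Q$-probability $1-o(1)$, we have $|\tau_t-e^{t/\alpha}|\le\frac12$ and
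\begin{equation}\label{Source}
c\le\beta(\Sigma_t)-\tau_t\le Ce^{t/\alpha},\qquad t\le\varsigma\wedge T .
\end{equation}
Let $G_{u,t}$ solve $\dd G=\dd W\,G$ with $G_{u,u}=I$. Since $\dd W\,\Sigma\,\dd W^T=(\tau I-d^{-2}\Sigma)\dd t$, variation of constants gives
\begin{equation}\label{Duhamel}
\Sigma_t=G_{0,t}G_{0,t}^T+\int_0^t\big(\beta(\Sigma_u)-\tau_u\big)G_{u,t}G_{u,t}^T\,\dd u .
\end{equation}

Let $v$ be a unit vector, and let $Y$ be either $G_{u,t}v$ or $(G_{u,t}^{-1})^Tv$. In the second case, $\dd Y=-\dd W^TY+\frac{d-1}{d^2}Y\dd t$. Put $j:=(s_c-s)d$. In both cases the $\Q$-drift of $|Y|^j$ is at most
\[
j\Big(s+\frac12+\frac j{2d}+\frac1d\Big)|Y|^j\le j\Big(s_c+\frac12\Big)|Y|^j=\frac j{2\alpha}|Y|^j .
\]
Define
\[
\Xi_u:=\sup_{u\le t\le T}e^{-(t-u)/\alpha}\max\big(\|G_{u,t}\|_{\op}^2,\|G_{u,t}^{-1}\|_{\op}^2\big).
\]
The maximal inequality and \eqref{Net} give $\Q(\Xi_u>4a^2)\le2\cdot5^da^{-(s_c-s)d}$ for $a>0$, and hence $\E_\Q\Xi_u\le C$. By Markov's inequality, $X:=\Xi_0+\int_0^T\Xi_u\dd u$ is at most $CT$ with $\Q$-probability at least $\frac34$.

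Suppose that this event and \eqref{Source} both occur, and let $t\le\varsigma\wedge T$. By \eqref{Duhamel}, $\Sigma_t\preceq Ce^{T/\alpha}X\,I$. For a lower bound, we keep the first term of \eqref{Duhamel} if $t\le1$, and the integral over $[t-1,t]$ if $t>1$. With Jensen's inequality, this gives $\Sigma_t\succeq(c/X)I$. Thus
\[
\frac cT\,I\preceq\Sigma_t\preceq CTe^{T/\alpha}I,\qquad t\le\varsigma\wedge T,
\]
where $c$ and $C$ do not depend on $C_0$. If $C_0>\max(C,1/c)$, the matrix $\Sigma_{\varsigma\wedge T}$ lies in the interior of $\Omega$, and so $\varsigma>T$. Therefore $\Q(\varsigma>T)\ge\frac34-o(1)$, which completes the proof. \qed

\appendix
\section{Proof of Proposition \ref{Moments}}\label{App}
We start two particles from independent uniform points of an arbitrary ball. By Theorem \ref{Gram} with $k=1$, their squared distance $q$ never vanishes. The function $\Psi(q):=(1+q^{1-\alpha})^{-1}$ satisfies $0\le q\Psi''\le2|\Psi'|$. By \eqref{Pair} and \eqref{Dbound}, for $d\ge9$ the drift of $\Psi(q)$ is at most
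\[
-D(q)|\Psi'(q)|\le-c_d(1+q)^{-2}\le-c_d|\chi(z-z')| .
\]
Since $0\le\Psi\le1$, the conditional expectation of $\int_t^\infty|\chi(z-z')|\,\dd t'$ given the past is at most $C_d$, for every $t$. Expanding powers into time-ordered integrals, we see that $X:=\int_0^\infty|\chi(z-z')|\,\dd t$ satisfies $\E X^j\le j!\,C_d^j$ for every $j$.

Let $\theta^{(t)}:=\int_0^tK_{0,t'}F(\dd t')$. Given $U$, the average of $\theta^{(t)}$ over the ball is a centred Gaussian variable with variance at most $\E[X\,|\,U]$. Its moments are thus bounded uniformly in $t$ and in the ball. Shrinking the ball shows that the martingale $t\mapsto\theta^{(t)}(x)$ is bounded in every $L^p(\Prob)$, and so it converges in these spaces. \qed

\end{document}
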